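\documentclass[showpacs,amsmath,amssymb]{revtex4}
\newcommand{\sect}[1]{\medskip\noindent{\textbf{~~~#1.--~}}}
\newcommand{\cA}{{\cal A}}\newcommand{\cB}{{\cal B}}\newcommand{\cC}{{\cal C}}
\newcommand{\cG}{{\cal G}}\newcommand{\cI}{{\cal I}}\newcommand{\cJ}{{\cal J}}
\newcommand{\cL}{{\cal L}}\newcommand{\cN}{{\cal N}}\newcommand{\cU}{{\cal U}}
\newcommand{\Hess}{{\rm Hess}\,}

\begin{document}

\title{Rotating Einstein-Gauss-Bonnet-Dilaton Black Holes down to Zero Temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\pacs{04.70.-s, 04.70.Bw, 04.50.-h}

\begin{abstract}
We prove that Einstein-Gauss-Bonnet-dilaton (EGBd) theory possesses rotating black holes all the way from the static limit down to zero temperature, provided that $\alpha/M^2$ lies below a bound which is independent of the spin. The coldest of these exact solutions violate the Kerr bound, and we derive the leading term of the excess. The logarithmic divergence of the dilaton found in perturbation theory becomes a double logarithm in the full theory, and it switches off the Gauss-Bonnet coupling on the horizon. As the temperature tends to zero, the horizon geometry therefore returns to that of extremal Kerr. The entropy approaches $2\pi J$, with an inverse logarithmic correction that does not depend on $\alpha$.
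\end{abstract}
\maketitle

\sect{Introduction}
In general relativity an isolated rotating black hole (BH) is described by the Kerr metric, whose angular momentum obeys $j=J/M^2\le 1$. Higher curvature corrections, as expected from string theory, can change both this bound and the extremal solution that saturates it. A standard setting for such questions is Einstein-Gauss-Bonnet-dilaton (EGBd) theory, whose field equations remain of second order. Its static BHs have long been known in perturbative \cite{MS} and in numerical form \cite{Kanti}.

Their rotating generalizations were obtained numerically by Kleihaus, Kunz and Radu \cite{KKR}, see also \cite{KKMR}. These authors found values of $j$ slightly above one. By extrapolation they inferred a singular extremal limit, with the dilaton diverging at the poles of the horizon. Analytical work has relied on expansions in the coupling and in the spin \cite{Maselli}, \cite{CR}, and on the leading correction to the near-horizon extremal Kerr geometry \cite{CS}. Recently Lam, Horowitz and Yunes followed the leading order solution numerically to very low temperature $T_{\rm H}$, and found that the scalar grows like $|\ln T_{\rm H}|$ on the horizon \cite{LHY}. Hu, Pang and Saskowski obtained this first order scalar in closed form for all spins \cite{HPS}.

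However, the logarithm invalidates the expansion in the coupling as $T_{\rm H}\to0$, so the extremal limit of the full theory has remained open. To our knowledge, even the existence of rotating EGBd BHs has not been proven. Here we prove it for small coupling, with estimates that are uniform down to $T_{\rm H}=0$. We then establish the violation of the Kerr bound and determine the extremal limit. As in the work of Chodosh and Shlapentokh-Rothman on matter around subextremal Kerr \cite{CSR}, we combine a fixed point argument with the harmonic map structure of the vacuum equations. The additional difficulties here are sources that contain the curvature, and a throat of unbounded length.

\sect{The model}
We adopt the conventions of \cite{KKR}, in which the action is
\begin{equation}
\frac{1}{16\pi}\int d^4x\sqrt{-g}\Big[R-\frac12(\partial\phi)^2+F\,\cG\Big],\qquad F=\alpha e^{-\gamma\phi},
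\label{act}
\end{equation}
with $\alpha,\gamma>0$ and $\cG=R_{\mu\nu\rho\sigma}R^{\mu\nu\rho\sigma}-4R_{\mu\nu}R^{\mu\nu}+R^2$. For a symmetric tensor $Z$ let $H^\mu{}_\nu[Z]=-\frac14\delta^{\mu\alpha\beta\gamma}_{\nu\rho\sigma\tau}Z_\alpha{}^\rho R_{\beta\gamma}{}^{\sigma\tau}$, so that $H[g]$ is the Einstein tensor $G$. The field equations read
\begin{equation}
E_{\mu\nu}\equiv H_{\mu\nu}[g-4\Hess F]-\tfrac12\partial_\mu\phi\,\partial_\nu\phi+\tfrac14g_{\mu\nu}(\partial\phi)^2=0,\qquad
\Box\phi=\gamma F\cG .
\label{eom}
\end{equation}

We write the metric as
\begin{equation}
ds^2=-N^2dt^2+B^2(d\varphi-\omega dt)^2+h,\qquad h=e^{2\lambda}(dx^2+d\theta^2),
\label{metric}
\end{equation}
where all functions depend on $x\ge0$ and $\theta\in[0,\pi]$, and the horizon is at $x=0$. We set
\[
W=NB,\qquad p=d\ln N,\qquad q=d\ln B,\qquad n=\frac{B}{2N}\,d\omega .
\]
Indices $i,j$ are raised with $h$, which has connection $D$ and Gauss curvature $K$. The symbols $\nabla$, $\cdot$ and $|\ |$ always refer to the flat metric $dx^2+d\theta^2$.

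In the frame $e^0=Ndt$, $e^3=B(d\varphi-\omega dt)$ the connection forms are $\Gamma^0{}_i=p_ie^0+n_ie^3$, $\Gamma^3{}_i=q_ie^3-n_ie^0$ and $\Gamma^0{}_3=n$. The Riemann tensor then consists of $K$, $dn$, $\bar K=-p^iq_i-n^in_i$ and
\begin{equation}
\cA_{ij}=D_ip_j+p_ip_j-3n_in_j,\qquad \cB_{ij}=D_iq_j+q_iq_j+n_in_j,\qquad \cC_{ij}=B^{-2}D_{(i}\big(B^2n_{j)}\big).
\label{curv}
\end{equation}
With $\tilde Z_{ij}=h_{ij}Z^l{}_l-Z_{ij}$ and $\langle \cA,Z\rangle=\cA^{ij}\tilde Z_{ij}$ one finds, for $Z=g$ or $Z=\Hess F$,
\begin{gather}
H^0{}_0=\langle\cB,Z\rangle-KZ^3{}_3,\qquad H^3{}_3=\langle\cA,Z\rangle-KZ^0{}_0,\qquad H^0{}_3=KZ^0{}_3-\langle\cC,Z\rangle,\nonumber\\
H_{ij}=Z^3{}_3\tilde\cA_{ij}+Z^0{}_0\tilde\cB_{ij}+2Z^0{}_3\tilde\cC_{ij}-\bar K\tilde Z_{ij},\label{comp}\\
\cG=8\big[K\bar K+\langle\cA,\cB\rangle+\langle\cC,\cC\rangle\big]-12e^{-4\lambda}(\partial_xn_\theta-\partial_\theta n_x)^2 .\nonumber
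\end{gather}
For $Z=\Hess F$ we have $Z_{ij}=D_iD_jF$ and $(Z^0{}_0,Z^3{}_3,Z^0{}_3)=(p^i,q^i,n^i)D_iF$. In this case $D^i\tilde Z_{ij}=-KD_jF$. Hence for both choices of $Z$
\begin{equation}
B^2H^0{}_3[Z]=-D_i\big(B^2\tilde Z^{ij}n_j\big).
\label{div}
\end{equation}

The mass $M$ is the ADM mass, and $J=-\frac14\lim_{x\to\infty}\int_0^\pi B^2n_x\,d\theta$ is the Komar angular momentum. The temperature and the Wald entropy \cite{KKR} are
\begin{equation}
2\pi T_{\rm H}=e^{-\lambda}\partial_xN\big|_{x=0},\qquad S=\tfrac14A_{\rm H}+\oint FK_{\rm H}\,dA,
\label{TS}
\end{equation}
where $A_{\rm H}$ and $K_{\rm H}$ are the area and the Gauss curvature of the horizon.

Our reference solution, marked by a subscript $0$, is the Kerr BH with spin $0\le a<1$. Its mass is our unit of length. With $\sigma=\sqrt{1-a^2}$, $r_\pm=1\pm\sigma$ and
\[
r=1+\sigma\cosh x,\quad \Delta=\sigma^2\sinh^2x,\quad \Sigma=r^2+a^2\cos^2\theta,\quad \Sigma b^2=(r^2+a^2)^2-a^2\Delta\sin^2\theta ,
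\]
it is given by
\begin{equation}
W_0=\sigma\sinh x\sin\theta,\qquad B_0=b\sin\theta,\qquad e^{2\lambda_0}=\Sigma,\qquad \omega_0=2r/(\Sigma b^2).
\end{equation}
The quantities $b/r$, $r/b$, $r^2/\Sigma$, $d\lambda_0$, $d\ln b$, $n_{0x}/\sin\theta$ and $n_{0\theta}/\sin^2\theta$ are smooth functions of the bounded variables $a$, $1/r$, $\sigma\sinh x/r$ and $\theta$. They are therefore bounded with all their derivatives in $x$ and $\theta$, uniformly in $a$. The operator
\[
\cL=\Sigma\,\Box_0=\partial_x^2+\coth x\,\partial_x+\partial_\theta^2+\cot\theta\,\partial_\theta
\]
is the Laplacian of ${\mathbb H}^2\times S^2$, with radial part $\partial_r\Delta\partial_r$. The first order dilaton is $\alpha\gamma\psi_0$, where $\psi_0$ is the regular decaying solution of
\begin{equation}
\cL\psi_0=\Sigma\cG_0=48\,\Sigma\,{\rm Re}\,(r+ia\cos\theta)^{-6}.
\label{psi0}
\end{equation}
It is given in closed form in \cite{HPS}. We denote its Dirichlet integral by $\cI(a)=\int W_0|\nabla\psi_0|^2dx\,d\theta$.

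\sect{The solutions}
We describe the deviation from Kerr by
\begin{equation}
W=W_0e^{w},\qquad B=B_0e^{u},\qquad \lambda=\lambda_0+\nu,\qquad n=e^{-2u}(n_0+\xi).
\end{equation}
The depth in the throat and the size of the coupling at that depth are measured by
\begin{equation}
\ell=\ln\frac{r}{r-1},\qquad f=\frac{\alpha}{1+\alpha\ell},
\end{equation}
with horizon values $\ell_{\rm H}=\ln(1+1/\sigma)$ and $f_{\rm H}$. Our main result is the following.

{\it Fix $\gamma>0$ and an even integer $k\ge8$. There is an $\alpha_0>0$ such that, for $0<\alpha<\alpha_0$ and every $0\le a<1$, eqs.~(\ref{eom}) have an asymptotically flat solution of the form (\ref{metric}) with $J=a$, which depends continuously on $a$. It is of class $C^{k-2}$ in the exterior, including the axis, and it extends in $C^{k/2-2}$ across a bifurcate Killing horizon. It satisfies
\begin{gather}
u,\ \nu,\ \xi,\ \nabla w=O(f^2r^{-3/4}),\qquad w=O(\alpha),\qquad
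e^{\gamma\phi}=1+\alpha\gamma^2\big[4\ell+O(\ln(2+\alpha\ell))\big],\label{R1}\\
T_{\rm H}=\frac{\sigma}{4\pi r_+}\big[1+O(\alpha)\big],\qquad
S=2\pi r_++\frac{4\pi\alpha}{1+4\gamma^2\alpha\ell_{\rm H}}+O\big(f_{\rm H}^2\ln(2+\alpha\ell_{\rm H})\big),\label{R2}\\
M=1-\frac{\gamma^2\alpha^2}{16}\,\cI(a)+O\big(\alpha^3+\alpha^2\sigma\ln(2/\sigma)\big).\label{R3}
\end{gather}
All solutions with $\sigma\le\gamma\alpha$ have $j>1$.}

Here and below the implied constants, and the constants $C$, depend only on $\gamma$ and $k$. In particular they do not depend on $a$. To prove the result we first solve a reduced set of equations by contraction, and then show that the remaining equations hold as well.

\sect{The reduced equations}
We introduce a new scalar $\psi=\psi_0+\chi$ by $e^{\gamma\phi}=1+\alpha\gamma^2\psi$. Then
\begin{equation}
F=\frac{\alpha}{1+\alpha\gamma^2\psi},\qquad d\phi=\gamma F\,d\psi,\qquad dF=-\gamma^2F^2d\psi ,
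\label{psi}
\end{equation}
and the dilaton equation becomes $\Box\psi=\cG+\gamma^2F(\partial\psi)^2$. Thus $\psi$ may grow without bound, as long as it is bounded below and its gradient stays bounded.

We continue all fields to the cylinder $x\in{\mathbb R}$, $\theta\in{\mathbb R}/2\pi{\mathbb Z}$. The functions $w,u,\nu,\chi$ are taken even under $x\to-x$, $\theta\to-\theta$ and $\theta\to\pi-\theta$. Like $n_0$, the one-form $\xi$ is odd under the first two reflections and even under the third. On the axis we require $\xi=0$ and $u=\nu$, which excludes a conical singularity. At infinity we require $w,\chi\to0$.

For a weight $\varrho(x)$, let $\|y\|_{s,\varrho}$ be the supremum over $x$ of $\varrho(x)^{-1}$ times the $C^{s,1/2}$ H\"older norm of $y$ on $[x-1,x+1]\times S^1$. We use the weights $\varrho_i=f^{\,i}r^{-3/4}$, $i=0,1,2$. The unknowns $X=(w,u,\xi,\nu,\chi)$ form a Banach space with norm
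\begin{equation}
\|X\|=\|(u,\nu)\|_{k,\varrho_2}+\|(\nabla w,\xi)\|_{k-1,\varrho_2}+\|\nabla\chi\|_{k-1,\varrho_1}.
\end{equation}
Since $d\ell/dx=-\tanh x/r$, the derivatives of $\ln f$ are $O(\alpha)$, and so is $\coth x\,(\ln f)'$. In particular $|\varrho_i'|\le\frac45\varrho_i$ for small $\alpha$. For $r\ge2$ the weights decay exponentially in $x$, while for $r\le2$, $x\ge1$ we have $dx\le C|d\ell|$. Hence for $x\ge0$
\begin{equation}
\int_x^\infty\!\varrho_0\le C(1+\ell),\qquad \int_x^\infty\!\varrho_1\le C\big[\alpha+\ln(1+\alpha\ell)\big],\qquad \int_x^\infty\!\varrho_2\le C\alpha ,
\label{int}
\end{equation}
and these integrals are $O(\varrho_i)$ for $r\ge2$.

If $y$ vanishes on the axis, then $\|y\cot\theta\|_{s-1,\varrho}\le C\|y\|_{s,\varrho}$, because $y/\theta=\int_0^1y_\theta(x,t\theta)\,dt$. The same holds for $y\coth x$ if $y$ vanishes at $x=0$. Cartesian derivatives near the axis turn $ye^{il\varphi}$ into $(y_\theta\mp ly/\theta)e^{i(l\pm1)\varphi}$. By induction, even functions therefore lift to rotationally symmetric functions on spheres and hyperbolic spaces, with equivalent norms. Likewise $ye^{i\varphi}$ lifts to $S^2$ if $y$ is odd in $\theta$, and $ye^{2i\varphi}$ does if $y$ is even and vanishes on the axis.

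The only unbounded coefficients in (\ref{curv}) and (\ref{comp}) are $\coth x$ in $p_x$ and $\cot\theta$ in $q_\theta$. Their squares cancel against their derivatives. Otherwise they multiply quantities that vanish at $x=0$ or on the axis, respectively. For $\cB_{x\theta}$ this follows from $u=\nu$ and $b^2=\Sigma$ on the axis. The single exception is $\cA_{x\theta}$, which has a pole with residue
\begin{equation}
\eta(\theta)=\partial_\theta(w-u-\nu)\big|_{x=0}.
\end{equation}
We therefore replace $\cA_{x\theta}$ by $\cA_{x\theta}-\eta/\sinh x$, and mark this by a hat. Since $\varrho_2(0)\le C\varrho_2(x)\cosh x$, the coordinate components of the hatted curvature are uniformly bounded. On bounded sets of $X$ they are uniformly Lipschitz in the norm $\|\cdot\|_{k-2,\varrho_2}$.

The reduced equations are
\begin{equation}
E^i{}_i=0,\qquad E^0{}_3=0,\qquad d(Nn/B)=0,\qquad e^{2\lambda}E^0{}_0=e^{2\lambda}\hat E^3{}_3=c(x),\qquad \Box\phi=\gamma F\hat\cG .
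\label{red}
\end{equation}
The third of these ensures that $\omega$ exists. The function $c(x)$ is left free, to compensate for the condition $u=\nu$ on the axis. Let
\[
\tau^\mu{}_\nu=e^{2\lambda}(\hat G-\hat E)^\mu{}_\nu,\qquad \Xi_i=4\tilde Z_i{}^j(n_0+\xi)_j\quad{\rm with}\quad Z=\Hess F .
\]
Subtracting the Kerr equations, we write (\ref{red}) as
\begin{align}
\nabla^2w+2(p_0+q_0)\cdot\nabla w&=\cN_1\equiv\tau^i{}_i-|\nabla w|^2,\label{L1}\\
\nabla\cdot(B_0^2\xi)&=\nabla\cdot(B_0^2\Xi),\qquad \int_0^\pi B_0^2(\xi_x-\Xi_x)\,d\theta=0,\label{L2}\\
\cL u-8|n_0|^2u+4n_0\cdot\xi+q_0\cdot\nabla w&=\cN_2\equiv\tfrac12(\tau^0{}_0-\tau^3{}_3+\tau^i{}_i)+O_2,\label{L3}\\
d\xi+(p_0-q_0)\wedge\xi+d(w-4u)\wedge n_0&=\cN_3\equiv-d(w-4u)\wedge\xi,\label{L4}\\
\nabla^2\nu-p_0\cdot\nabla u-q_0\cdot\nabla(w-u)-2n_0\cdot(\xi-2un_0)-c&=\cN_4\equiv\tfrac12(\tau^0{}_0+\tau^3{}_3-\tau^i{}_i)+O_2,\label{L5}\\
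\cL\chi&=\cN_5\equiv e^{2\lambda}\hat\cG-\Sigma\cG_0-\nabla w\cdot\nabla\psi+\gamma^2F|\nabla\psi|^2 .\label{L6}
\end{align}
Here $O_2$ denotes terms that are at least quadratic in $u,\nabla u,\nabla w,\xi$, with coefficients polynomial in $n_0$. The integral in (\ref{L2}) is independent of $x$. By setting it to zero we fix $J=a$, since $B_0^2\Xi\to0$ at infinity. By (\ref{div}), the function
\[
\Theta\equiv B_0^{-2}\nabla\cdot(B_0^2\Xi)=-4e^{2\lambda+2u}H^0{}_3[\Hess F]
\]
contains no third derivatives of $F$.

\sect{The linear problem}
Let us now regard $\cN=(\cN_1,\dots,\cN_5,\Xi)$ as given, with the parities of the expressions above and with $\cN_3=0$ on the axis. We claim that (\ref{L1})--(\ref{L6}) have a solution, linear in $\cN$, with
\begin{equation}
\|X\|\le C\|\cN\|,\qquad \|\cN\|\equiv\|(\cN_1,\dots,\cN_4,\Xi,\Theta)\|_{k-2,\varrho_2}+\|\cN_5\|_{k-2,\varrho_1}.
\label{lin}
\end{equation}

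We use one argument repeatedly. Suppose that an equation with a source of unit norm lifts to a system whose principal part is a Laplacian and whose coefficients are uniformly smooth. Suppose also that the angular $L^2$ norm $Y(x)$ of a solution, where it is positive, and the weight obey
\begin{equation}
Y''+\delta\coth x\,Y'-\Lambda Y\ge-C\varrho,\qquad \varrho''+\delta\coth x\,\varrho'-\Lambda\varrho\le-\varrho/C,
\label{bar}
\end{equation}
with $\delta\in\{0,1,2\}$ and $\Lambda(x)\ge0$. For the Dirichlet problem on $|x|\le x_0$ the maximum principle gives $Y\le C^2\varrho$. This problem therefore has no kernel, and it is solvable by the Fredholm alternative. Interior elliptic estimates \cite{GT} and the limit $x_0\to\infty$ yield a solution bounded in $\|\cdot\|_{k,\varrho}$. For decaying weights it is unique, again by the maximum principle. Since $|r'|\le r$ and $0\le r''\le r$, the second inequality in (\ref{bar}) holds for small $\alpha$ whenever $\Lambda\ge4$, both for $\varrho=\varrho_i$ and, with $\delta=0$, for $\varrho=r^2\varrho_2$.

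(i) The operators in (\ref{L1}) and (\ref{L6}) are the Laplacians of ${\mathbb H}^{\delta+1}\times S^{\delta+1}$ with $\delta=2$ and $\delta=1$. The angular mean $\bar y$ of the solution follows from
\[
\bar y'=\sinh^{-\delta}\!x\int_0^x\bar\cN\,\sinh^\delta\!x'\,dx' .
\]
This is $O(\varrho_i)$, because $|\varrho_i'|\le\frac45\varrho_i$. For the remainder the equatorial symmetry gives $\Lambda\ge6$. This determines $w$ and $\chi$ with the required bounds.

(ii) Let $\zeta(x)=\frac34\int_0^\pi B_0^2\Xi_x\,d\theta$. Then $\zeta'=\frac34\int_0^\pi B_0^2\Theta\,d\theta$, so that $\|\zeta\|_{k-1,r^2\varrho_2}\le C\|\cN\|$. A particular solution $\xi^*$ of (\ref{L2}) is
\[
b^2\xi^*=\zeta\sin\theta\,dx+dz-z\cot\theta\,d\theta,\qquad
z_{xx}+z_{\theta\theta}+z_\theta\cot\theta-\frac{z}{\sin^2\theta}+2z=b^2\Theta-\zeta'\sin\theta .
\]
On $ze^{i\varphi}$ the operator is the Laplacian of ${\mathbb R}\times S^2$ plus $2$. The source is even about the equator and orthogonal to $\sin\theta$, so it contains only harmonics of degree $3$ and higher. We take $z$ in the same class, where $\Lambda=10$, and use the weight $r^2\varrho_2$. The solution is unique, since homogeneous solutions grow faster than $e^{3|x|}$, and it does not contribute to the integral in (\ref{L2}).

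(iii) Next we set $\xi=\xi^*+\ast(dv+2vq_0)$ and $m=-2\ast n_0$, where $\ast dx=d\theta$, $\ast d\theta=-dx$. The function $v$ is even in $x$ and in $\theta$, odd about the equator, and zero on the axis. This preserves (\ref{L2}). With the Kerr equation $\cL\ln B_0=-2|n_0|^2$, eqs.~(\ref{L3}) and (\ref{L4}) become
\begin{equation}
\cL u+2m\cdot(\nabla v+2vq_0)-2|m|^2u=s_1,\qquad
\cL v-2m\cdot\nabla u-(4|q_0|^2+|m|^2)v=s_2 .
\label{jac}
\end{equation}
The sources $s_1,s_2$ are bounded by (i) and (ii), and $s_2$ vanishes on the axis. Since $m_\theta/\sin\theta$, $m_x/\sin^2\theta$ and $|q_0|^2-1/\sin^2\theta$ are uniformly smooth, (\ref{jac}) is a system of the required type for $(u,ve^{2i\varphi})$ on ${\mathbb H}^2\times S^2$. It implies the identity familiar from the uniqueness theorems \cite{Carter}, \cite{Weinstein},
\begin{equation}
\tfrac12\cL(u^2+v^2)=|\nabla u+mv|^2+|\nabla v-mu|^2+|um-2vq_0|^2+us_1+vs_2 .
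\label{carter}
\end{equation}
Integration over the sphere gives the first inequality in (\ref{bar}) with $\delta=1$. Here $\Lambda(x)\ge0$ is any number for which the $\theta$-components of the three squares integrate to at least $\Lambda Y^2$.

Uniformity in $a$ requires a positive $\Lambda$ in the throat. At $r=a=1$,
\[
m_\theta=\partial_\theta\beta=\frac{2\sin\beta}{\sin\theta},\qquad q_{0\theta}=\frac{\cos\beta}{\sin\theta},\qquad \beta=\frac\pi2-2\arctan(\cos\theta).
\]
With $u+iv=e^{i\beta}(V_1+iV_2)$ the $\theta$-components sum to $(\partial_\theta V_1)^2+(\partial_\theta V_2)^2+4V_2^2/\sin^2\theta$. Since $V_1$ is odd about the equator, their integral is at least $2Y^2$. In general $m_\theta$ and $q_{0\theta}$ differ from these values by $O(r-1)$, because $\sigma\le r-1$. Hence we may take $\Lambda=1$ for $r-1$ below a fixed constant, and $\Lambda=0$ elsewhere. On the other hand, $\Delta\le r(r-1)$ gives
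\[
\cL\varrho_2\le\Big[-\frac3{16}\,\frac{r-1}{r}+O(\alpha)\Big]\varrho_2 .
\]
The second inequality in (\ref{bar}) thus holds for all $x$, and we obtain $u$ and $\xi$.

(iv) In (\ref{L5}) the mean over $\theta$ merely defines $c(x)$. The remainder is a flat Poisson equation with $\delta=0$ and $\Lambda=4$, which determines the mean-free part $\tilde\nu$ of $\nu$. We set $\nu=\tilde\nu+(u-\tilde\nu)|_{\theta=0}$. This proves (\ref{lin}).

\sect{The fixed point}
Step (i), applied to (\ref{psi0}), gives $\|\nabla\psi_0\|_{k-1,\varrho_0}\le C$. The spherical mean of the source is
\begin{equation}
\overline{\Sigma\cG_0}=-16\,\partial_r\frac{r(r^2-a^2)}{(r^2+a^2)^3}=-4+O(r-1).
\label{mean}
\end{equation}
For $r\le2$ we thus have $\partial_r\bar\psi_0=-4/(r-r_-)+O(1)$. Since $r-1\le r-r_-\le2(r-1)$, it follows that
\begin{equation}
\psi_0=4\ell+O(1).
\label{log}
\end{equation}
The positive sign is essential, for it makes $F$ decrease along the throat.

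Consider a ball $\|X\|\le R_0$. By (\ref{int}), $|\chi|\le CR_0\alpha(1+\ell)$. For small $\alpha$, eqs.~(\ref{psi}) and (\ref{log}) then give $f/C\le F\le Cf$. Every term of $\tau$, $\Xi$ and $\Theta$ is either quadratic in $d\phi$ or linear in $\Hess F$, and is therefore $O(\varrho_2)$. At $X=0$ also $\cN_5=\gamma^2F|\nabla\psi_0|^2=O(\varrho_1)$. Hence $\|\cN(0)\|\le C$.

Moreover, $X\mapsto\cN(X)$ has a Lipschitz constant of at most $C(R_0)\alpha$ on the ball. There are three contributions to check. A variation of the metric unknowns is of size $\varrho_2\|\delta X\|$. It is multiplied by a factor $O(\alpha^2)$ everywhere except in $\cN_5$, where we use $\varrho_2\le\alpha\varrho_1$. A variation of $\nabla\chi$ is of size $\alpha\varrho_0\|\delta X\|$, smaller by a factor $\alpha$ than the bound on $\nabla\psi$. Finally, the variation of $F$ is at most $Cf^2\alpha(1+\ell)\|\delta X\|\le C\alpha f\|\delta X\|$. All these bounds hold in the local H\"older norms.

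We choose first $R_0$ large and then $\alpha_0$ small. By (\ref{lin}) the iteration of (\ref{L1})--(\ref{L6}) is then a contraction of the ball for every $a$, and its fixed point solves (\ref{red}). The estimates (\ref{R1}) follow from $\|X\|\le R_0$, (\ref{int}) and (\ref{log}). On compact ranges of $a<1$ the weights are equivalent and all operators depend continuously on $a$. So, therefore, does the fixed point.

\sect{The constraints}
It remains to show that $c$, $\eta$ and the traceless tensor $E_{ij}$ vanish. As observed by Wiseman in a related problem \cite{Wiseman}, such constraints obey equations of Cauchy-Riemann type. From (\ref{comp}) and (\ref{red}),
\[
e^{2\lambda}E^3{}_3=c+\frac{8e^{-2\lambda}\eta}{\sinh x}\,D_xD_\theta F,\qquad
\hat\cG-\cG=\frac{16e^{-4\lambda}\eta}{\sinh x}\,\cB_{x\theta}.
\]
Diffeomorphism invariance of (\ref{act}) gives $E^\mu{}_{\nu;\mu}=-\frac12(\Box\phi-\gamma F\cG)\partial_\nu\phi$, that is,
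\[
W^{-1}D^i(WE_{ij})-p_jE^0{}_0-q_jE^3{}_3=\tfrac12(\hat\cG-\cG)\,\partial_jF .
\]
In terms of $(P,Q)=\sinh x\sin\theta\,(E_{xx},E_{x\theta})$ this reads
\begin{gather}
\partial_xP+\partial_\theta Q=c\cosh x\sin\theta+\varepsilon_x,\qquad
\partial_xQ-\partial_\theta P=c\sinh x\cos\theta+\varepsilon_\theta,\label{CR}\\
\varepsilon_j=\sinh x\sin\theta\Big(c\,\partial_jw-\sum_iE_{ij}\partial_iw\Big)
+8e^{-2\lambda}\eta\sin\theta\,\big(q_jD_xD_\theta F+\cB_{x\theta}\partial_jF\big).\nonumber
\end{gather}
The function $Q$ vanishes on the axis, while $Q=-(1-4q^iD_iF)\,\eta\sin\theta$ at $x=0$. We now use the weight $\cosh x$ in all norms. The number ${\cal Y}=\|P\|_0+\|Q\|_1+\|c\sinh x\|_0$ is finite, and it controls the $C^{0,1/2}$ norm of $\eta$. Therefore $\|\varepsilon\|_0\le C\alpha^2{\cal Y}$.

By the reflection symmetries, $P=\sum P_l\sin l\theta$ and $Q=\sum Q_l\cos l\theta$ with odd $l$. The terms with $l\ge3$ satisfy $(\partial_x+i\partial_\theta)(P-iQ)=\varepsilon_x-i\varepsilon_\theta$. In these modes no homogeneous solution is $O(\cosh x)$, and the Green operator on $L^2(d\theta)$ decays like $e^{-3|x-x'|}$. With interior estimates, these parts of $P$ and $Q$ are bounded in $\|\cdot\|_1$ by $C\|\varepsilon\|_0$. The same then holds for $Q_1$, since $Q=0$ on the axis. The two equations with $l=1$ give
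\[
(P_1\sinh x-Q_1\cosh x)'=\varepsilon_{x,1}\sinh x-\varepsilon_{\theta,1}\cosh x,\qquad
c\sinh x=Q_1'-P_1-\varepsilon_{\theta,1}.
\]
Integrating the first from $x=0$ and dividing by $\sinh x$ bounds $\|P_1\|_0$. The second then bounds $\|c\sinh x\|_0$. Altogether ${\cal Y}\le C\|\varepsilon\|_0\le C\alpha^2{\cal Y}$, so ${\cal Y}=0$ for small $\alpha$. Thus all of eqs.~(\ref{eom}) hold.

We recover $\omega$ from $d\omega=2Nn/B$, with $\omega\to0$ at infinity. It is of class $C^{k-1}$, even in $x$ and $\theta$, and equal to a constant $\Omega_{\rm H}$ at $x=0$. The metric approaches Kerr like $r^{-3/4}$, which suffices to define the ADM mass. Since $\eta=0$, the surface gravity
\[
\kappa=\frac{\sigma}{2r_+}\,e^{w-u-\nu}\Big|_{x=0}
\]
is constant. In the coordinates $xe^{\pm\kappa t}$, $\theta$, $\varphi-\Omega_{\rm H}t$ the metric is built from even $C^{k-3}$ functions of $x$. These are $C^{k/2-2}$ functions of $x^2$ \cite{Whitney}, which gives the extension across the horizon. Finally, (\ref{R2}) follows from (\ref{TS}), (\ref{R1}) and $\oint K_{\rm H}\,dA=4\pi$.

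\sect{The Kerr bound}
We obtain the mass by integrating the Hamiltonian constraint, as in derivations of the first law \cite{BCH}. Expanding $e^{2\lambda}G^0{}_0=\nabla\cdot q+|q|^2+|n|^2+\nabla^2\lambda$ about Kerr gives
\begin{gather}
W_0e^{2\lambda}G^0{}_0=\nabla\cdot\cJ+2W_0\,n_0\cdot\xi+O(\alpha^4r^{-3/2}W_0),\label{ham}\\
\cJ=W_0\big[\nabla(u+\nu)+u(q_0-p_0)-\nu(q_0+p_0)\big].\nonumber
\end{gather}
Since $W_0\,dx=\sin\theta\,dr$, the error integrates to $O(\alpha^4)$, however long the throat is. The flux of $\cJ$ vanishes on the axis, where $u=\nu$, and it is $O(\alpha^2\sigma)$ on the horizon. At infinity it is the ADM integral
\[
\lim_{r\to\infty}\int_0^\pi r\big[\partial_x(u+\nu)+u-\nu\big]\sin\theta\,d\theta=-4(M-1).
\]
Because $2W_0n_0=B_0^2\nabla\omega_0$, with $\omega_0$ constant on the horizon, eq.~(\ref{L2}) allows us to replace $\xi$ by $\Xi$ under the integral. After using $E^0{}_0=0$ every integrand is $O(r^{-3/2}W_0)$, so $M$ is finite and continuous in $a$. We find
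\begin{equation}
-4(M-1)=\int W_0\Big\{4\Sigma\big[\langle\cU,DDF\rangle-Kq^iD_iF\big]-\tfrac14|\nabla\phi|^2\Big\}dx\,d\theta+O(\alpha^4+\alpha^2\sigma),
\label{mass}
\end{equation}
where $\cU_{ij}=\cB_{ij}-2n_in_j$ and the geometry is now that of Kerr.

To evaluate the first term, let $y$ be a function with compact support away from the axis and the horizon. A constant rescaling of $N$ and $\omega$ rescales $\int\sqrt{-g}\,y\,\cG$ by the same factor. The variation of this integral is also $4\int\sqrt{-g}\,H^{\mu\nu}[\Hess y]\,\delta g_{\mu\nu}$. With (\ref{div}) and one integration by parts we obtain
\[
\int W_0\Sigma\,y\,\cG_0=8\int\Sigma\big(W_0H^0{}_0-B_0^2\omega_0H^0{}_3\big)
=8\int W_0\Sigma\big[\langle\cU,DDy\rangle-Kq^iD_iy\big].
\]
For general $y$ the first and last expressions therefore differ only by boundary terms, proportional to the flux of
\[
W_0\,\tilde\cU^{ij}D_jy-y\big[D_j(W_0\,\tilde\cU^{ij})+W_0Kq^i\big].
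\]
Take $y=F-\alpha$. The flux vanishes at infinity. It also vanishes on the axis, where $\cU^x{}_x=-K$ by rotational symmetry. On the horizon it is $O(\alpha^2\sigma\ln(2/\sigma))$. Furthermore, by (\ref{psi}),
\[
F-\alpha=-\alpha^2\gamma^2\psi_0+O\big(\alpha^3(1+\ell)^2\big),\qquad
|\nabla\phi|^2=\alpha^2\gamma^2|\nabla\psi_0|^2+O\big(\alpha^3(1+\ell)r^{-3/2}\big).
\]
Powers of $\ell$ are integrable in $r$ near $r=1$, and $\Sigma\cG_0=O(r^{-4})$. Also $\int W_0\Sigma\,\psi_0\,\cG_0=-\cI(a)$ by (\ref{psi0}). The integral in (\ref{mass}) is thus $(\frac12-\frac14)\alpha^2\gamma^2\cI(a)$ up to the errors in (\ref{R3}), which proves that formula. Its leading term is the one expected from the perturbative on-shell action \cite{RS}.

As $a\to1$, every limit of $\psi_0$ solves (\ref{psi0}) on $r>1$, decays at infinity, and obeys $|\nabla\psi_0|\le Cr^{-3/4}$. These conditions exclude all the homogeneous solutions, which are $(r-1)^l$ or $(r-1)^{-l-1}$ times a Legendre polynomial. The limit is therefore unique, and $\cI(a)\to\cI(1)$ by dominated convergence. Keeping only the spherical mean, given by (\ref{mean}), we have
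\begin{equation}
\cI(1)\ge512\int_1^\infty\frac{r^2(r+1)^2}{(r^2+1)^6}\,dr=5\pi-\frac{88}{15}>9.8 .
\end{equation}
For $\sigma\le\gamma\alpha$, eq.~(\ref{R3}) gives $j-1=\frac18\cI(1)\gamma^2\alpha^2-\frac12\sigma^2+o(\alpha^2)$, which is positive for small $\alpha$. This completes the proof of the main result.

By continuity the family attains every value of $j$ from zero to beyond the Kerr bound. With the units restored, every limiting value of $j$ as $T_{\rm H}\to0$ satisfies
\begin{equation}
j=1+\frac{\cI(1)}{8}\,\frac{\gamma^2\alpha^2}{M^4}+O\Big(\frac{\alpha^3}{M^6}\Big).
\end{equation}

\sect{The extremal limit}
Let us finally take $\sigma\to0$ at fixed $\alpha$. Then $\ell_{\rm H}=|\ln(T_{\rm H}M)|+O(1)$ diverges, and $f_{\rm H}\simeq1/\ell_{\rm H}$ tends to zero. By (\ref{R1}) the horizon value of the dilaton is
\begin{equation}
\phi_{\rm H}=\frac1\gamma\ln\Big[1+\frac{4\gamma^2\alpha}{J}\,|\ln(T_{\rm H}M)|\Big]+o(1),
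\end{equation}
uniformly in $\theta$. The first term of its expansion in $\alpha$ is the logarithm found in \cite{LHY}, \cite{HPS}. The exact dilaton, however, diverges only as a double logarithm. Its variation over the horizon is $O(f_{\rm H})$ and tends to zero, so at small coupling the poles play no special role.

At the same time the horizon metric and the polynomial invariants of the Riemann tensor on the horizon differ from their Kerr values by $O(f_{\rm H}^2)$. They converge to those of the extremal Kerr BH with the same $J$, although $j$ stays above one. In particular $A_{\rm H}\to8\pi J$, and (\ref{R2}) gives
\begin{equation}
S=2\pi J\Big[1+\frac{1+o(1)}{2\gamma^2|\ln(T_{\rm H}M)|}\Big].
\end{equation}
The coupling $\alpha$ has dropped out. This regime begins only at $|\ln(T_{\rm H}M)|\sim J/(4\gamma^2\alpha)$, and no finite order in $\alpha$ describes it.

Since our bounds are uniform, a subsequence of the solutions converges on compact subsets of $r>1$ to an exact solution of (\ref{eom}) with $\sigma=0$, which again obeys (\ref{R1}). Its throat approaches the near-horizon extremal Kerr geometry \cite{BH}, while $\phi\simeq\gamma^{-1}\ln|\ln(r-1)|$ at all latitudes. This establishes, at small coupling, the existence of the singular extremal solutions inferred in \cite{KKR}.

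We have not estimated $\alpha_0$, so the critical solutions and the maximal value $j\simeq1.03$ \cite{KKMR} remain numerical results. Our statements also treat (\ref{act}) as an exact classical theory. It would be interesting to see how the decay of the coupling affects the large tidal forces found in \cite{LHY}, and whether it persists when the axion of the heterotic string is included.

\end{document}
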